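\documentclass[fleqn,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{maincor}{Corollary \ref{examples}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}

\title{Hyperbolization of groups with splittings of finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a hyperbolic group $G$ is built from the trivial group by finite
extensions and by splittings over subgroups of finite height whose inclusions
are quasi-isometric embeddings. Equivalently, suppose $G$ acts properly and
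cocompactly on a CAT(0) cube complex. Then $G$ acts convex cocompactly on the
infinite-dimensional real hyperbolic space. For every $\epsilon>0$ it also acts
convex cocompactly on a finite-dimensional Hadamard manifold with sectional
curvatures in $[-1-\epsilon,-1]$. In particular $G$ is a CAT($-1$) group. This
answers a question of Gromov for all cubulated hyperbolic groups.

\medskip\noindent
{\bf Keywords.} Hyperbolic groups; splittings of groups; CAT($-1$) spaces;
convex cocompactness; cube complexes.
\end{abstract}

\section{Introduction}

Let $G$ be a hyperbolic group \cite{Gromov}. The negative curvature of $G$ is
a coarse property, and one would like to know when it comes from a space that
is negatively curved at every scale. For Haken 3-manifolds this is the content
of Thurston's hyperbolization theorem: the manifold is cut along surfaces, and
hyperbolic structures on the pieces are deformed until they match (see
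\cite{McM}). The coarse part of that argument has been carried over to groups.
Bestvina and Feighn \cite{BF} showed when the glued group is hyperbolic, Mitra
\cite{Mitra} showed when the subgroup along which one glues is quasiconvex, and
Swarup \cite{Swarup} used both results to prove a weak hyperbolization theorem.
Mitra's criterion is stated in terms of height \cite{GMRS}.

\begin{definition}
A subgroup $H$ of $G$ has {\it finite height} if there is $k$ such that
$\bigcap_{i=1}^k g_iHg_i^{-1}$ is finite whenever the cosets
$g_1H,\ldots,g_kH$ are distinct.
\end{definition}

\begin{theorem}[\cite{Mitra}]\label{mitra}
Let $G=G_1*_HG_2$ or $G=G_1*_H$ be hyperbolic, where the vertex and edge groups
are hyperbolic and both inclusions of $H$ are quasi-isometric embeddings. Then
$H$ is quasiconvex in $G$ exactly when it has finite height in $G$.
\end{theorem}

The groups that play the part of atoroidal Haken manifolds are therefore the
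following.

\begin{definition}
The groups with a {\it hierarchy of finite height} form the smallest class of
hyperbolic groups that contains the trivial group, and contains $G$ whenever
\begin{enumerate}
\item a subgroup of finite index in $G$ is in the class, or
\item $G$ splits as in Theorem \ref{mitra}, with vertex groups in the class and
$H$ of finite height.
\end{enumerate}
\end{definition}

\begin{definition}
An isometric action on a complete CAT($-1$) space is {\it convex cocompact} if
it is proper and cocompact on some non-empty invariant closed convex subset. A
{\it CAT($-1$) group} is a group acting properly and cocompactly on a proper
CAT($-1$) space.
\end{definition}

The strong form of hyperbolization is a question of Gromov
\cite[\S7.B]{Gromov2}.

\begin{question}
Is every hyperbolic group a CAT($-1$) group? The case that corresponds to
Thurston's theorem is that of groups with a hierarchy of finite height.
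\end{question}

We prove that the answer in this case is yes, and that the space can be taken
to be Riemannian, with curvature as close to constant as one wishes. Let
$\HH^\infty$ denote the separable infinite-dimensional real hyperbolic space.

\begin{mainthm}
Let $G$ be a hyperbolic group with a hierarchy of finite height. Then
\begin{enumerate}
\item $G$ acts convex cocompactly on $\HH^\infty$.
\item For every $\epsilon>0$, $G$ acts convex cocompactly on a complete, simply
connected, finite-dimensional Riemannian manifold with sectional curvatures in
$[-1-\epsilon,-1]$.
\end{enumerate}
In particular $G$ acts properly and cocompactly on a proper finite-dimensional
CAT($-1$) space.
\end{mainthm}

Call a group {\it cubulated} if it acts properly and cocompactly on a CAT(0)
cube complex. The hypothesis of the theorem is used through the work of Wise
and Agol:

\begin{theorem}[\cite{Wise,Agol}]\label{wise}
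A hyperbolic group has a hierarchy of finite height if and only if it is
cubulated. The quasiconvex subgroups of such a group are separable.
\end{theorem}

Indeed, by Theorem \ref{mitra} our class is Wise's class $\mathcal{QVH}$, which
consists of the virtually compact special hyperbolic groups
\cite[Theorem 13.3]{Wise}, \cite[Theorem 10.2]{Agol}. These are the cubulated
hyperbolic groups, by \cite[Theorem 1.1]{Agol} and the criterion of \cite{BW}.
Separability is proved in \cite{HW}. Thus Theorem \ref{main} applies to every
cubulated hyperbolic group.

\begin{maincor}
The conclusions of Theorem \ref{main} hold for finitely presented $C'(1/6)$
groups, one-relator groups with torsion, hyperbolic free-by-cyclic groups, and,
with overwhelming probability, random groups at density less than $1/6$.
\end{maincor}

As far as we know, CAT($-1$) metrics were available only for special families
of cubulated groups. One can replace Euclidean cubes by hyperbolic ones if no
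link contains an empty square \cite{Gromov}. Hyperbolic Coxeter groups were
treated by Moussong \cite{Moussong}, and hyperbolic limit groups and groups
satisfying a uniform version of $C'(1/6)$ by Brown \cite{Brown1,Brown2}. Brady
and Crisp \cite{BC} showed that passing from CAT(0) to CAT($-1$) can force the
dimension to increase. Convex cocompact actions on real hyperbolic spaces were
found by M.~Kapovich \cite{Kap} for certain polygons of finite groups. The
closest result that covers all cubulated hyperbolic groups is that of Douba,
Fl\'echelles, Weisman and Zhu \cite{DFWZ}, who construct Anosov
representations. There the symmetric space has higher rank and contains flats.

Our action on $\HH^\infty$ is a deformation of the affine action on Hilbert
space given by a cube complex \cite{NR}. For trees, deformations of this kind
are given by an explicit formula and were studied by Burger, Iozzi and Monod
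\cite{BIM}; see also \cite{MP}. We borrow two further ideas: Mineyev's
averaging along geodesics \cite{Min} in Lemma \ref{flow}, and Berg's technique
of gradual exchange \cite{Berg} in Lemma \ref{projection}.

\section{Preliminaries}

Hyperbolic metric spaces will be geodesic, with $\delta$-thin triangles. The
first two lemmas are standard; see \cite{CDP,GhH}.

\begin{lemma}\label{nearest}
Given $\delta$ and $\kappa$ there is $c$ with the following property. Let $Y$
be a $\kappa$-quasiconvex subset of a $\delta$-hyperbolic space, and let
$\bar x,\bar y$ be points of $Y$ nearest to $x,y$.
\begin{enumerate}
\item $d(x,z)\ge d(x,\bar x)+d(\bar x,z)-c$ for all $z\in Y$.
\item If $d(\bar x,\bar y)>c$, then every geodesic $[x,y]$ passes within $c$ of
$\bar x$, and $d(x,y)\ge d(x,Y)+d(y,Y)$.
\end{enumerate}
\end{lemma}

\begin{definition}
A {\it Lorentz space} is a real vector space with a symmetric bilinear form $B$
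and a vector $o$, such that $B(o,o)=-1$ and $(o^\perp,B)$ is a separable
infinite-dimensional Hilbert space. The sheet of $\{B(y,y)=-1\}$ containing
$o$, with the metric $\cosh d(y,y')=-B(y,y')$, is $\HH^\infty$. The {\it Klein
coordinate} of $y$ is the point $z$ of the open unit ball of $o^\perp$ for
which $y$ is proportional to $o+z$.
\end{definition}

Finitely many points of $\HH^\infty$ always lie in a totally geodesic $\HH^k$,
so $\HH^\infty$ is CAT($-1$).

\begin{lemma}\label{local}
There is a universal constant $\delta_0$ such that, if $a>0$ and points
$y_i\in\HH^\infty$ satisfy
\[
d(y_i,y_{i+2})\ge\max\{d(y_i,y_{i+1}),d(y_{i+1},y_{i+2})\}+2\delta_0+a
\]
for all $i$, then $d(y_i,y_j)\ge a|i-j|$.
\end{lemma}

\begin{lemma}\label{cc}
Let a finitely generated group act on $\HH^\infty$, or on a Hadamard manifold
with curvatures in $[-1-\epsilon,-1]$. If an orbit map is a quasi-isometric
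embedding, then the closed convex hull of the orbit is a proper space on which
the action is proper and cocompact.
\end{lemma}

\begin{proof}
The orbit is quasiconvex. In a pinched Hadamard manifold its convex hull
therefore lies in a bounded neighborhood of it \cite{Bow}, which suffices.

In $\HH^\infty$, let $y$ lie in the convex hull of the orbit but not in the
orbit. A positive combination of unit vectors pointing from $y$ to orbit points
vanishes, so two of them make an angle of at least $\pi/2$. Hence $y$ is
uniformly close to a geodesic between orbit points, and so to the orbit. It
remains to see that the closed hull is proper. Use Klein coordinates centered
at an orbit point $o$. The point at distance $t$ from $o$ on a geodesic to
another orbit point is at bounded distance from the orbit, and balls contain
finitely many orbit points. Letting $t\to\infty$ shows that the orbit is
totally bounded in the norm of $o^\perp$. Its closed convex hull in $o^\perp$
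is thus compact, and properness follows.
\end{proof}

For the rest of \S\S2--4 we fix an infinite hyperbolic group $G$ acting
properly and cocompactly on a CAT(0) cube complex $X$ of dimension $n$. We give
$X$ the $\ell^1$ metric $d$, which is $\delta$-hyperbolic for some $\delta>0$.
Unless stated otherwise, $C$ denotes a constant depending only on $X$ and $G$
which may change from line to line, and `bounded' means bounded by such a
constant.

We use the following facts about convex subcomplexes (see \cite{Wise}). They
are contractible. Three of them that meet pairwise have a common point.
Nearest point projection onto one of them is single-valued and 1-Lipschitz. The
convex hull of the $r$-neighborhood of one of them lies in its
$n\lceil r\rceil$-neighborhood.

Let $\Sigma$ be the barycentric subdivision of $X$ and $Z$ its vertex set. We
identify a cube with its barycenter. A simplex of $\Sigma$ is a chain of cubes
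$\sigma_0\subset\cdots\subset\sigma_k$, so its vertices are canonically
ordered; we call $\sigma_k$ its {\it top cube}. The set $Z$ is also the vertex
set of the cubical subdivision of $X$, and geodesics between points of $Z$ will
be edge paths in that subdivision.

Let $\W$ be the set of hyperplanes. For $u\in\W$ let $N(u)$ be the smallest
convex subcomplex containing the $3\delta$-neighborhood of the carrier of $u$,
and let $\pi_u:X\to N(u)$ be the projection. Fix $b>0$ such that a ball of
radius $t$ contains at most $Ce^{bt}$ points of $Z$ and meets $N(u)$ for at
most $Ce^{bt}$ hyperplanes $u$.

For distinct $u,w\in\W$ let $Y(u,w)=N(u)\cup N(w)$ if these two sets meet. If
they do not, let $Y(u,w)$ be their union with one shortest edge path of $X$
joining them.

\begin{lemma}\label{pairs}
The subcomplex $Y=Y(u,w)$ is $2\delta$-quasiconvex. For each $r$ there is $r'$,
independent of $u$ and $w$, such that every non-empty subset of $Y$ of diameter
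at most $r$ lies in a contractible subcomplex of $Y$ of diameter at most $r'$.
If $N(u)\cap N(w)=\emptyset$, the stabilizer of $\{u,w\}$ is finite.
\end{lemma}

\begin{proof}
Two points of $Y$ are joined in $Y$ by a concatenation of at most three
geodesics, which gives quasiconvexity. If $N(u)$ meets $N(w)$, then a convex
subcomplex meeting both of them meets their intersection. So any convex
subcomplex meeting $Y$ does so in a contractible set, and the second assertion
follows in this case.

Now let $N(u)\cap N(w)=\emptyset$. The set $I_r$ of points within $r$ of both
has diameter bounded in terms of $r$. For if two of its points were very far
apart, the midpoint of a geodesic between them would be within $2\delta$ of
both carriers, and so would lie in $N(u)\cap N(w)$. This shows that the
stabilizer is finite.

It also shows that two points of $Y$ at distance at most $r$ are joined in $Y$
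by a path whose length is bounded in terms of $r$. If one is in $N(u)$ and the
other in $N(w)$, then both of them and the whole connecting path lie in $I_r$.
If one is in $N(u)$ and the other on the connecting path, then the second is
within $r$ of the end of that path, because the path is shortest. The other
cases are symmetric or immediate. So a subset of diameter $r$ lies in a
connected subcomplex $S\subset Y$ of controlled diameter. Replacing
$S\cap N(u)$ and $S\cap N(w)$ by their convex hulls makes $S$ contractible.
\end{proof}

\section{Complexes of Lorentz spaces}

In this section we attach a Lorentz space to each cube of $X$. These are the
local hyperbolic structures that will have to be matched. They depend on a
parameter $\tau>0$, always assumed small. The constants $C$ do not depend on
$\tau$.

\subsection*{\it Construction of local forms}

Fix a vertex $x_*$ of $X$. Let $E=\ell^2(\W)$, with orthonormal basis $e_u$ and
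inner product $\langle\,,\rangle$, and let $V=\RR\oplus E$. For a vertex $x$
put
\[
p_x=\Big(1,\ \sum_{u\text{ separates }x_*\text{ from }x}e_u\Big).
\]
For a cube $\sigma$ let $p_\sigma$ be the mean of the $p_x$ over its vertices.
The rule $\gamma p_x=p_{\gamma x}$ defines a linear action of $G$ on $V$ which
permutes the vectors $\pm e_u$. On the algebraic span of the $p_x$ define a
symmetric form by
\[
B(p_{x_*},p_{x_*})=-1,\qquad B(p_{x_*},e_u)=-\tau/2,\qquad
B(e_u,e_w)=\tau\langle e_u,e_w\rangle .
\]
For vertices $x,y$ we get
\begin{equation}\label{horo}
B(p_x,p_y)=-1-\frac{\tau}{2}\,d(x,y),
\end{equation}
so $B$ is $G$-invariant. Formula (\ref{horo}) places the vertices of $X$ on a
horosphere. We retain it only near each cube.

Let $\W(\sigma)=\{u:\sigma\subset N(u)\}$. This set has bounded cardinality and
contains the hyperplanes dual to $\sigma$. Put
\[
V_\sigma={\rm span}\{p_\sigma,\ e_u:u\in\W(\sigma)\},\qquad
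E_\sigma=\ell^2(\W\setminus\W(\sigma)).
\]
Then $V=V_\sigma\oplus E_\sigma$. If $\sigma\subset\sigma'$, then
$p_\sigma\in V_{\sigma'}\subset V_\sigma$. Let $B_\sigma$ be the form on $V$
which equals $B$ on $V_\sigma$, equals $\tau\langle\,,\rangle$ on $E_\sigma$,
and makes these two subspaces orthogonal. It equals $\tau\langle\,,\rangle$ on
all of $E$ and is negative on $p_\sigma$, so $(V,B_\sigma)$ is a Lorentz space.
Each $\gamma\in G$ is an isometry from $B_\sigma$ to $B_{\gamma\sigma}$.

\subsection*{\it Construction of the algebra}

Seen from a cube $\sigma$, a hyperplane $u$ has the {\it position}
$z_\sigma(u)=\pi_u(\sigma)\in Z$. Add an index $0$, standing for the basis
vector $p_\sigma$, with position $z_\sigma(0)=\sigma$. Put
\[
m(t)=e^{-(2b+2)t}(1+t)^{-2}.
\]
If $A$ is an operator on $V$ with matrix $A(i,j)$ in the basis
$\{p_\sigma\}\cup\{e_u\}$, define
\[
\|A\|_\sigma=\sup_{i,j}\frac{|A(i,j)|}{m(d(z_\sigma(i),z_\sigma(j)))}.
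\]

\begin{lemma}\label{algebra}
Matrices with $\|A\|_\sigma<\infty$ define operators on $\ell^2$ of norm at
most $C\|A\|_\sigma$, and $\|AA'\|_\sigma\le C\|A\|_\sigma\|A'\|_\sigma$. If
$\sigma,\sigma'$ lie in a common cube, then
$\|A\|_{\sigma'}\le C\|A\|_\sigma$.
\end{lemma}

\begin{proof}
A point of $Z$ is the position of boundedly many indices. So the row and column
sums of $|A|$ are at most $C\|A\|_\sigma$, and Schur's test gives the first
claim. For the second we must show that
\[
\sum_{z\in Z}m(d(p,z))\,m(d(z,q))\le C\,m(d(p,q)).
\]
Let $l=d(p,q)$. Suppose $z$ is at distance $t$ from $[p,q]$, with a nearest
point at distance $i$ from $p$. By Lemma \ref{nearest} its term is at most
$Ce^{-(4b+4)t}m(i)m(l-i)$. There are at most $Ce^{bt}$ such $z$ for given
half-integers $i,t$, and $\sum_i m(i)m(l-i)\le Cm(l)$. Finally, passing from
$\sigma$ to $\sigma'$ moves each position by at most $n$, and the change of
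basis and its inverse have bounded norm.
\end{proof}

\begin{lemma}\label{reference}
There is a $G$-equivariant family of isometries
$r_{\sigma\sigma'}:(V,B_\sigma)\to(V,B_{\sigma'})$, for $\sigma\subset\sigma'$,
such that $r_{\sigma\sigma'}$ is the identity on $V_{\sigma'}$ and on
$E_\sigma$, and $\|r_{\sigma\sigma'}-I\|_{\sigma'}\le C\tau$.
\end{lemma}

\begin{proof}
For $u\in\W(\sigma)\setminus\W(\sigma')$ let
$v_u=\lambda p_{\sigma'}+\sum_{w\in\W(\sigma')} c_we_w$ be the $B$-orthogonal
projection of $e_u$ to $V_{\sigma'}$. The equations $B(v_u,e_w)=0$ give
$|c_w|\le|\lambda|/2$. The equation $B(v_u,p_{\sigma'})=\pm\tau/2$ then gives
$\lambda=O(\tau)$. The vectors $e_u-v_u$ form a basis of the orthogonal
complement of $V_{\sigma'}$ in $V_\sigma$. Their Gram matrix is $\tau\Gamma$
with $\Gamma=I+O(\tau)$. Define
\[
r_{\sigma\sigma'}^{-1}e_u=\sum_w\Gamma^{-1/2}(u,w)\,(e_w-v_w).
\]
No choices were made, so the family is equivariant.
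\end{proof}

\subsection*{\it Construction of connections}

\begin{definition}
An {\it operator $k$-cochain} $\alpha$ assigns, $G$-equivariantly, to each
$k$-simplex $s$ of $\Sigma$ with top cube $\sigma$ a skew-symmetric operator
$\alpha_s$ on $E_\sigma$, extended by zero on $V_\sigma$. We require that
$\|\alpha\|=\sup_s\|\alpha_s\|_\sigma$ be finite. The cochain has {\it finite
range} if there is $r$ such that $\alpha_s(u,w)=0$ whenever $d(\sigma,N(u))>r$
or $d(\sigma,N(w))>r$.
\end{definition}

Operator $k$-cochains form a Banach space, and the simplicial coboundary $D$
takes them to operator $(k+1)$-cochains. For fixed $u\ne w$ the entries
$\alpha_s(u,w)$ form a real cochain on $\Sigma$ that vanishes on
$N(u)\cup N(w)$.

An operator 1-cochain $\alpha$ defines a {\it connection}, that is, the family
of isometries
\[
g_{\sigma\sigma'}=\exp(\alpha_{\sigma\sigma'})\,r_{\sigma\sigma'}:
(V,B_\sigma)\to(V,B_{\sigma'}).
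\]
Note that $g_{\sigma\sigma'}$ is the identity on $V_{\sigma'}$. On a simplex
$\sigma_0\subset\cdots\subset\sigma_k$ write $g_{ij}=g_{\sigma_i\sigma_j}$. The
holonomy $K_{012}=g_{12}g_{01}g_{02}^{-1}$ of a triangle is an isometry of
$B_{\sigma_2}$ fixing $V_{\sigma_2}$ pointwise. It is therefore an orthogonal
operator on $E_{\sigma_2}$. If $\tau$ and $\|\alpha\|$ are small, its logarithm
is defined by the power series. These logarithms form an operator 2-cochain
$F(\alpha)$, the {\it curvature}. If $\alpha$ has finite range then so does
$F(\alpha)$.

\begin{lemma}\label{curvature}
If $\tau$, $\|\alpha\|$ and $\|\beta\|$ are small, then
\begin{enumerate}
\item $\|F(\alpha)\|\le C(\tau+\|\alpha\|)$.
\item $\|F(\alpha-\beta)-F(\alpha)+D\beta\|\le
C(\tau+\|\alpha\|+\|\beta\|)\|\beta\|$.
\item $\|DF(\alpha)\|\le C(\tau+\|\alpha\|)\|F(\alpha)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{algebra} we may compute in the algebra of the top cube. On a
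triangle, $F(\alpha)$ is a convergent power series in the operators
$\alpha_{ij}$ and $r_{ij}-I$. It has no constant term, and its linear term in
$\alpha$ is $\alpha_{12}-\alpha_{02}+\alpha_{01}=D\alpha$. This gives (1) and
(2). On a 3-simplex we have the Bianchi identity
\[
K_{123}K_{013}=g_{23}K_{012}g_{23}^{-1}K_{023},
\]
both sides being equal to $g_{23}g_{12}g_{01}g_{03}^{-1}$. Take logarithms and
use $\|g_{23}-I\|_{\sigma_3}\le C(\tau+\|\alpha\|)$ together with (1). This
gives (3).
\end{proof}

The proof of the main theorem now runs as follows. A connection with
$F(\alpha)=0$ matches all the local forms and gives an action of $G$ on
$\HH^\infty$. As always in deformation theory, the obstruction is a second
cohomology group. Here it can be treated one matrix entry at a time. The
$(u,w)$ entry of the curvature lives on $X$ relative to $N(u)\cup N(w)$, and
hyperbolicity lets us sweep it off to infinity in the directions from which $u$
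and $w$ keep the same positions. Once the connection is flat, the decay of its
entries shows that the hyperplanes already crossed by a geodesic hardly
interact with those still ahead. Distances then grow as they do in a tree.
Finally, separability provides an almost invariant finite-dimensional subspace
of $\HH^\infty$, and its translates can be blended into an invariant
submanifold that is almost totally geodesic.

\section{Proof of Main Theorem}

We begin with a version of Mineyev's averaging in which the target is a
quasiconvex set. Write $|\cdot|_1$ for the $\ell^1$ norm of a measure or chain.

\begin{lemma}\label{flow}
Let $Y=Y(u,w)$. There are probability measures $\mu_j(x)$ on $Z$, for $x\in Z$
and $j\ge0$, which are equivariant under the stabilizer of $Y$ and have the
following properties. The measure $\mu_0(x)$ is supported on $Y$. If $x\in Y$
then all $\mu_j(x)$ are the point mass at $x$. For every simplex $s$ of
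$\Sigma$ not contained in $Y$ there is $j_0\ge 0$ such that, for all vertices
$x,x'$ of $s$,
\begin{enumerate}
\item $\mu_j(x)$ is the point mass at $x$ for $j>j_0$;
\item $|\mu_j(x)-\mu_j(x')|_1\le2\theta^{j_0-j}$ for $j\le j_0$, where
$0<\theta<1$ depends only on $X$;
\item the union $S_j$ of the supports of the $\mu_j(x')$, $x'\in s$, is at
bounded distance from a shortest path from $x$ to $Y$, and $S_j\cup S_{j+1}$
has bounded diameter.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $d(y,Y)$ the {\it level} of $y$. Let $c$ be as in Lemma \ref{nearest}, and
put $c_1=4\delta+2c+1$. We first note:

\smallskip\noindent
$(*)$ If $y,y'$ have level at least $t+d(y,y')+c_1$, then points of level $t$
on shortest paths from $y$ and $y'$ to $Y$ are within $c_1$ of each other.
\smallskip

\noindent
Indeed, the ends of the two paths in $Y$ are within $c$ of each other by Lemma
\ref{nearest}. The point of level $t$ on the first path is more than $2\delta$
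from $[y,y']$. By thinness of quadrilaterals it is within $2\delta+c$ of the
second path, and comparing levels gives $(*)$.

Put $\Delta=5n+4c_1$ and fix an integer $L\ge\Delta+c_1+n$. If $y\in Z$ has
level greater than $jL$, let $\Phi_j(y)$ be the set of points of $Z$ of level
$jL$ which are within $c_1$ of the point of level $jL$ on some shortest path
from $y$ to $Y$. By $(*)$ this set has diameter at most $4c_1$, and hence at
most $q$ elements for some $q\ge2$ depending only on $X$. Let $P_j$ be the
Markov operator that sends such a $y$ to the uniform measure on $\Phi_j(y)$,
and fixes points of level at most $jL$. Define
$\mu_j(x)=P_jP_{j+1}P_{j+2}\cdots x$; all but finitely many factors fix $x$.

Given $s$, let $j_0$ be the largest $j$ such that some vertex of $s$ has level
greater than $jL$. Then (1) holds. If all vertices of $s$ have level at least
$j_0L+n+c_1$, then $S_{j_0}$ has diameter at most $3c_1$ by $(*)$. Otherwise
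$S_{j_0}$ is within $2n+2c_1$ of $s$. In both cases $S_{j_0}$ has diameter at
most $\Delta$, and its points have level at least $j_0L-n$.

By descending induction, $(*)$ applies with $t=jL$ to any $y,y'\in S_{j+1}$
when $j<j_0$. It shows that $S_j$ has diameter at most $3c_1\le\Delta$, and
that $\Phi_j(y)$ meets $\Phi_j(y')$. So $P_j$ contracts the $\ell^1$ distance
between probability measures on $S_{j+1}$ by the factor $\theta=1-1/q$. This
proves (2). Fix a shortest path from $x$ to $Y$. Its point of level $jL$, or
$x$ itself if there is no such point, belongs to $S_j$. This proves (3).
\end{proof}

\subsection*{\it Construction of primitives}

For distinct $u,w\in\W$ and a real cochain $\omega$ on $\Sigma$, put
\[
\|\omega\|_{uw}=\sup_s\frac{|\omega(s)|}{m(d(\pi_u\sigma,\pi_w\sigma))},
\]
where $\sigma$ is the top cube of $s$.

\begin{lemma}\label{primitive}
There is a linear map $h$ from real $2$-cochains vanishing on $N(u)\cup N(w)$
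to real $1$-cochains vanishing on $N(u)\cup N(w)$, commuting with the
stabilizer of $\{u,w\}$, such that
\[
\|h\omega\|_{uw}\le C\|\omega\|_{uw},\qquad
\|\omega-Dh\omega\|_{uw}\le C\|D\omega\|_{uw}.
\]
The constant does not depend on $u$ or $w$.
\end{lemma}

\begin{proof}
Let $Y=Y(u,w)$. A connecting path contains no triangles, so the 2-cochains in
question vanish on $Y$.

Let $A_*$ be the complex of real alternating chains
$x_0\wedge\cdots\wedge x_k$ on the set $Z$. It contains the simplicial chains
of $\Sigma$. For a simplex $s=(x_0,\ldots,x_k)$ of $\Sigma$, in its canonical
order, put $\mu_j(s)=\mu_j(x_0)\wedge\cdots\wedge\mu_j(x_k)$ and
\[
Js=\sum_{j\ge0}\sum_{i=0}^k(-1)^i\,
\mu_j(x_0)\wedge\cdots\wedge\mu_j(x_i)\wedge
\mu_{j+1}(x_i)\wedge\cdots\wedge\mu_{j+1}(x_k).
\]
The terms with $j>j_0$ vanish because they have a repeated vertex. For the same
reason $Js=0$ if $s\subset Y$. The prism identity, summed over $j$, gives
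\begin{equation}\label{prism}
\partial Js+J\partial s=s-\mu_0(s).
\end{equation}
If $k\ge1$, each term of $Js$ has two factors $\mu,\mu'$ with the same
subscript, and $\mu\wedge\mu'=\mu\wedge(\mu'-\mu)$. So Lemma \ref{flow}(2)
gives $|Js|_1\le C$. By Lemma \ref{flow}(3) all tuples that occur have diameter
at most some constant $r$.

Next we construct a chain map $\Pi$ from tuples of diameter at most $r$ and
degree at most 3 to simplicial chains. It is to be the identity on simplices,
take tuples in $Y$ to chains in $Y$, and take each tuple to a chain of bounded
norm at bounded distance from it. The first two conditions are compatible
because $Y$ is a full subcomplex of $\Sigma$. Proceed by induction on the
degree. If a tuple $a$ is not a simplex, $\Pi\partial a$ is a reduced cycle of
bounded norm and diameter. It bounds in a subcomplex of bounded diameter, which
by Lemma \ref{pairs} can be taken in $Y$ if $a$ lies in $Y$. There are only
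finitely many isomorphism types of such subcomplexes, so we can take a filling
of bounded norm as $\Pi a$. We do this for one tuple in each orbit of the
stabilizer of $Y$, average with signs over the finite stabilizer of the tuple,
and extend equivariantly.

Define $h\omega(e)=\omega(\Pi Je)$ for edges $e$. This vanishes on $Y$. For a
triangle $s$ the chain $\Pi\mu_0(s)$ lies in $Y$, so (\ref{prism}) gives
\[
(\omega-Dh\omega)(s)=(D\omega)(\Pi Js).
\]
Both estimates follow once we know that $\pi_u$ and $\pi_w$ vary by a bounded
amount on $s$ together with the support of $\Pi Js$. By Lemma \ref{flow}(3) it
is enough to check this along a shortest path from a vertex $x$ of $s$ to $Y$.
Let $z$ be on that path and suppose $d(\pi_ux,\pi_uz)>c$. By Lemma
\ref{nearest} some $z'\in[x,z]$ is within $c$ of $\pi_ux\in Y$. Then
$d(z',z)\le d(z',Y)\le c$, and so $d(\pi_ux,\pi_uz)\le d(\pi_ux,z)\le2c$. The
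same holds for $w$.

If $N(u)$ meets $N(w)$, the stabilizer of $\{u,w\}$ preserves $Y$ and commutes
with $h$. Otherwise it is finite, and we replace $h$ by the average of its
conjugates.
\end{proof}

\begin{corollary}\label{opprimitive}
For every operator $2$-cochain $\omega$ of finite range there is an operator
$1$-cochain $\beta$ of finite range with
\[
\|\beta\|\le C\|\omega\|,\qquad
\|\omega-D\beta\|\le C\|D\omega\|+C\tau\|\omega\|.
\]
\end{corollary}

\begin{proof}
Choose one pair $\{u,w\}$ in each $G$-orbit. Its stabilizer acts on the real
cochain $\omega(u,w)$ by a sign character, and acts on $h\omega(u,w)$ by the
same character. So $\beta'(u,w)=h\omega(u,w)$ extends, by equivariance and skew
symmetry, to an operator 1-cochain. It satisfies $\|\beta'\|\le C\|\omega\|$
and $\|\omega-D\beta'\|\le C\|D\omega\|$.

Let $r$ be a range for $\omega$. Let $\chi:\RR\to[0,1]$ equal $1$ on
$(-\infty,r]$, vanish on $[r+1/\tau,\infty)$, and be affine in between. For a
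simplex $s$ with top cube $\sigma$ put
\[
\chi_s(u,w)=\chi(\max\{d(\sigma,N(u)),d(\sigma,N(w))\}),
\]
and let $\beta_s(u,w)=\chi_s(u,w)\beta'_s(u,w)$. Entrywise we have
$\chi\omega=\omega$, and $\chi$ varies by at most $n\tau$ over the faces of a
simplex. Hence $\omega-D\beta$ differs from $\chi(\omega-D\beta')$ by a cochain
of norm at most $C\tau\|\beta'\|$.
\end{proof}

\subsection*{\it Construction of the action}

\begin{proposition}\label{flat}
For all small $\tau$ there is an operator $1$-cochain $\alpha$ with
$F(\alpha)=0$ and $\|\alpha\|\le C\tau$. It is a norm limit of cochains of
finite range.
\end{proposition}

\begin{proof}
Start with $\alpha_0=0$. Given $\alpha_k$ of finite range, apply Corollary
\ref{opprimitive} to $F(\alpha_k)$ to get $\beta_k$, and put
$\alpha_{k+1}=\alpha_k-\beta_k$. By Lemma \ref{curvature} there is a fixed
$C_1$ such that $\|F(0)\|\le C_1\tau$ and, as long as $\|\alpha_k\|$ is small,
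\[
\|\beta_k\|\le C_1\|F(\alpha_k)\|,\qquad
\|F(\alpha_{k+1})\|\le C_1(\tau+\|\alpha_k\|)\|F(\alpha_k)\|.
\]
Take $\tau$ so small that $C_1(1+2C_1^2)\tau\le1/2$. By induction
$\|F(\alpha_k)\|\le2^{-k}C_1\tau$ and $\|\alpha_k\|\le2C_1^2\tau$. The
$\alpha_k$ converge, and their limit is as required.
\end{proof}

Let $g$ be the connection of this $\alpha$. Since $\Sigma$ is simply connected
and every triangle has trivial holonomy, there are unique isometries
$T_\sigma:(V,B_\sigma)\to(V,B_{x_*})$ with $T_{x_*}=I$ and
$T_{\sigma'}g_{\sigma\sigma'}=T_\sigma$. By equivariance of $g$, the isometry
\[
\rho(\gamma)=T_{\gamma\sigma}\,\gamma\,T_\sigma^{-1}
\]
does not depend on $\sigma$. So $\rho$ is a representation of $G$ on the
Lorentz space $(V,B_{x_*})$. For a vertex $x$ put $P_x=T_xp_x$. Then
$\rho(\gamma)P_x=P_{\gamma x}$.

If $e$ is an edge of $X$ with ends $x,y$, write
$g_{xy}=g_{ye}^{-1}g_{xe}=T_y^{-1}T_x$. This operator fixes $p_x$ and $p_y$,
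and $\|g_{xy}-I\|_x\le C\tau$. In particular $B_{x_*}(P_x,P_y)=-1-\tau/2$, so
all the $P_x$ lie on one sheet $\HH^\infty$, which $G$ preserves.

The next lemma shows that the linear growth in (\ref{horo}) has become
exponential.

\begin{lemma}\label{growth}
For every $T>0$ there is $C_T$, independent of $\tau$, such that
\[
\big|\cosh d(P_x,P_y)-e^{\tau d(x,y)/2}\big|\le C_T\,\tau
\]
for all vertices $x,y$ with $d(x,y)\le T/\tau$.
\end{lemma}

\begin{proof}
Let $x_0,\ldots,x_l$ be a geodesic edge path from $x$ to $y$. Let $u_k$ be the
hyperplane dual to $[x_k,x_{k+1}]$; these hyperplanes are distinct. Abbreviate
$p_k=p_{x_k}$, $g_k=g_{x_kx_{k+1}}$ and $e_k=p_{k+1}-p_k=\pm e_{u_k}$. We
transport $p_0$ along the path, writing
\[
v_k=g_{k-1}\cdots g_0\,p_0=a_kp_k+\xi_k,\qquad a_k\in\RR,\quad\xi_k\in E.
\]
For $\xi\in E$ write $(g_k-I)\xi=\lambda_k(\xi)p_{k+1}+R_k\xi$ with
$R_k\xi\in E$. The bound on $g_k-I$ gives
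\[
|\lambda_k(\xi)|\le C\tau\sup_w|\xi(w)|,\qquad
|R_k(w,w')|\le C\tau\,m(d(\pi_wx_k,\pi_{w'}x_k)).
\]
Since $g_kp_k=p_{k+1}-e_k$, we obtain
\begin{equation}\label{transport}
a_k=1+\sum_{j<k}\lambda_j(\xi_j),\qquad
\xi_k=-\sum_{j<k}a_je_j+\sum_{j<k}R_j\xi_j.
\end{equation}

We first show that $\xi_k$ is concentrated near the part of the path already
travelled. Let $t_k(w)$ be the distance from $N(w)$ to $[x_0,x_k]$, and put
\[
|\xi|_{(k)}=\sup_w|\xi(w)|\,e^{(b+1)t_k(w)}.
\]
This is non-increasing in $k$. By Lemma \ref{nearest}(2), applied to $x_k$ and
a point of $[x_0,x_k]$ nearest to $N(w')$, the distance from $\pi_{w'}x_k$ to
$[x_0,x_k]$ is at most $t_k(w')+c$. Therefore
\[
t_k(w)\le t_k(w')+d(\pi_wx_k,\pi_{w'}x_k)+c.
\]
As $m(t)\le e^{-(2b+2)t}$, it follows that
$|R_k\xi|_{(k)}\le C\tau|\xi|_{(k)}$. Let $A_k$ be the maximum of $|a_j|$ and
$|\xi_j|_{(j)}$ over $j\le k$. The $e_j$ with $j<k$ are, up to sign, distinct
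basis vectors, and $t_k(u_j)=0$. So (\ref{transport}) gives
$A_k\le1+C\tau\sum_{j<k}A_j$. Hence $A_k\le e^{CT}$ for $k\le l$.

Now we estimate the component of $\xi_k$ on the next hyperplane to be crossed.
If $j<k$, a hyperplane separating $x_j$ from $N(u_k)$ separates $x_j$ from
$x_k$, and so separates all of $[x_0,x_j]$ from $N(u_k)$. Thus
$t_j(u_k)=d(x_j,N(u_k))$. Only the last sum in (\ref{transport}) contributes to
$\langle\xi_k,e_k\rangle$, and therefore
\begin{equation}\label{ahead}
\sum_{k<l}|\langle\xi_k,e_k\rangle|\le
C_T\,\tau\sum_{j<l}\ \sum_{u\in\W}e^{-(b+1)d(x_j,N(u))}
\le C_T\,\tau l\le C_T.
\end{equation}

Put $c_k=\cosh d(P_{x_0},P_{x_k})=-B_{x_k}(v_k,p_k)$. Only boundedly many $e_u$
pair non-trivially with $p_k$ under $B_{x_k}$, so $|c_k-a_k|\le C_T\tau$. Since
$g_k$ is an isometry fixing $p_{k+1}=p_k+e_k$,
\[
c_{k+1}=-B_{x_k}(v_k,p_k+e_k)=c_k+\frac\tau2a_k-\tau\langle\xi_k,e_k\rangle.
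\]
By (\ref{ahead}), $c_{k+1}=(1+\tau/2)c_k+\varepsilon_k$ with
$\sum_{k<l}|\varepsilon_k|\le C_T\tau$. As $c_0=1$, the number $c_l$ is within
$C_T\tau$ of $(1+\tau/2)^l$, and hence of $e^{\tau l/2}$.
\end{proof}

\begin{theorem}\label{infinite}
Let $0<\eta<1$. For all small $\tau$ there are $\lambda>0$ and $C'$ such that
\[
(1-\eta)\lambda\,d(x,y)-C'\le d(P_x,P_y)\le\lambda\,d(x,y)+C'
\]
for all vertices $x,y$ of $X$. In particular the action $\rho$ on $\HH^\infty$
is convex cocompact.
\end{theorem}

\begin{proof}
Choose $T$ with $T-2-2\delta_0\ge(1-\eta)(T+1)$, and put
$k=\lfloor2T/\tau\rfloor$. Apply Lemma \ref{growth} with $4T$ in place of $T$.
For small $\tau$, vertices at distance at most $k$ have images at distance at
most $T+1$, and vertices at distance $2k$ have images at distance at least
$2T-1$. So Lemma \ref{local} applies, with $a=T-2-2\delta_0$, to the images of
every $k$th vertex of a geodesic edge path. The inequalities follow with
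$\lambda=(T+1)/k$. The last assertion is Lemma \ref{cc}.
\end{proof}

\subsection*{\it Construction of the manifold}

We now fix a value of $\tau$ for which Theorem \ref{infinite} holds, and a
finite symmetric generating set $S$ of $G$. From here on constants may depend
on $\tau$ and $S$. Put $o=P_{x_*}$. We shall enlarge $(V,B_{x_*})$ by an
orthogonal summand, and measure operators on the enlarged Lorentz space using
the Hilbert norm $\|to+z\|^2=t^2+B(z,z)$, $z\in o^\perp$. No constant will
depend on the summand.

\begin{lemma}\label{projection}
For every $\epsilon>0$ there are a finite-dimensional orthogonal representation
$\bar E$ of $G$ and an orthogonal projection $Q$ of finite rank on the Lorentz
space $V\oplus\bar E$, such that $Qo=o$ and
\[
\|sQs^{-1}-Q\|\le C\epsilon\qquad(s\in S).
\]
Here $G$ acts on $V$ through $\rho$.
\end{lemma}

\begin{proof}
Choose a cochain of finite range within $\epsilon$ of $\alpha$, and let $g'$ be
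its connection. There is $r$ such that $g'_{xy}e_u=e_u$ whenever $x,y$ are
adjacent vertices and $d(x,N(u))>r$.

Stabilizers of half-spaces are quasiconvex, hence separable by Theorem
\ref{wise}. There are finitely many orbits of pairs of half-spaces whose
hyperplanes $u,w$ satisfy $d(N(u),N(w))\le2(r+1/\epsilon+1)$. So there is a
normal subgroup $G'$ of finite index in $G$ such that two distinct half-spaces
forming such a pair never lie in the same $G'$-orbit. In particular $G'$ does
not exchange the sides of any hyperplane. Let $\bar E$ be spanned by unit
vectors indexed by the $G'$-orbits of half-spaces, where complementary
half-spaces give opposite vectors and the vectors are otherwise orthogonal. Let
$\bar e_u$ be the vector of the side of $u$ not containing $x_*$. The
assignment $\pm e_u\mapsto\pm\bar e_u$ is $G$-equivariant. Extend each form
$B_x$ by $\tau\langle\,,\rangle$ on $\bar E$, and each $g_{xy}$ and $g'_{xy}$
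by the identity.

Let $\vartheta:\RR\to[0,\pi/2]$ vanish on $(-\infty,r]$, equal $\pi/2$ on
$[r+1/\epsilon,\infty)$, and be affine in between. For a vertex $x$ put
$\vartheta_u=\vartheta(d(x,N(u)))$ and define $f_x:E\to V\oplus\bar E$ by
\[
f_xe_u=\sin\vartheta_u\,e_u-\cos\vartheta_u\,\bar e_u.
\]
By the choice of $G'$, $f_x$ is an isometric embedding, and
$\|f_x-f_y\|\le C\epsilon$ for adjacent $x,y$. Its image is orthogonal to
$p_x$, and has finite codimension because it contains all but finitely many
$e_u$. Let $Q_x=I-f_xf_x^*$ be the $B_x$-orthogonal projection onto the
orthogonal complement of this image. The family $Q_x$ is equivariant.

Since $\sin\vartheta_u=0$ when $d(x,N(u))\le r$, we have $g'_{xy}f_x=f_x$.
Hence $g_{xy}f_x$ is within $C\epsilon$ of $f_y$, in the coordinates at $y$. As
$g_{xy}$ is an isometry, $g_{xy}Q_xg_{xy}^{-1}$ is within $C\epsilon$ of $Q_y$.
Take $Q=Q_{x_*}$. Then $sQs^{-1}$ is the transport of $Q_{sx_*}$ to $x_*$ along
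a path of bounded length, and the lemma follows.
\end{proof}

\begin{theorem}\label{submanifold}
For every $\eta>0$ there is a finite-dimensional orthogonal representation
$\bar E$ of $G$ such that the hyperbolic space of $V\oplus\bar E$ contains a
non-empty, connected, $G$-invariant, smooth finite-dimensional submanifold $M$,
closed as a subset, whose second fundamental form satisfies
$|{\rm II}(v,v)|\le\eta|v|^2$.
\end{theorem}

\begin{proof}
Take $\bar E$ and $Q$ from Lemma \ref{projection}, with $\epsilon$ small. Write
$|\gamma|=d(o,\gamma o)$. By Theorem \ref{infinite} the word length of $\gamma$
is at most $C|\gamma|+C$. Telescoping along a shortest word, we find $c_2$ such
that
\[
\|\gamma Q\gamma^{-1}-Q\|\le C\epsilon\,e^{c_2|\gamma|},\qquad
\#\{\gamma:|\gamma|\le t\}\le Ce^{c_2t}.
\]
Put $q=2c_2+1$, and for $y\in\HH^\infty$ define
\[
A(y)=\frac{\sum_\gamma(\cosh d(y,\gamma o))^{-q}\,\gamma Q\gamma^{-1}}
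{\sum_\gamma(\cosh d(y,\gamma o))^{-q}}.
\]
Then $A(\gamma y)=\gamma A(y)\gamma^{-1}$.

Let $z$ be the Klein coordinate of $y$. The ratio
$\phi_\gamma(z)=\cosh d(y,\gamma o)/\cosh d(y,o)$ is an affine function of $z$
with gradient at most $e^{|\gamma|}$, and $\phi_1=1$. On each bounded subset of
$\HH^\infty$ the functions $e^{-|\gamma|}\phi_\gamma$ have a positive lower
bound. So the series converge there with all derivatives, and $A$ is smooth.
Let $R=1+\max_{s\in S}|s|$. Let $\Omega$ be the union of the closed ball of
radius $R+1$ about $o$ and the set of $y$ for which $o$ is a nearest point of
the orbit. The translates of $\Omega$ cover $\HH^\infty$. The orbit is
quasiconvex, so Lemma \ref{nearest}(1) gives $\phi_\gamma\ge e^{|\gamma|}/C$ on
$\Omega$. Consequently, at all points of $\Omega$, the operator $A-Q$ and its
first two derivatives in $z$ have norm at most $C\epsilon$.

For small $\epsilon$ the spectrum of $A(y)$ is thus close to $\{0,1\}$, first
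for $y\in\Omega$ and then, by equivariance, for all $y$. Let $Q(y)$ be the
Riesz projection for the part near $1$. It is smooth and equivariant, and
$Q(y)-Q$ satisfies the same estimates on $\Omega$. Define
\[
M'=\{y\in\HH^\infty:Q(y)y=y\}.
\]
This set is closed and $G$-invariant.

Write $o^\perp=U\oplus\ker Q$, where $U=o^\perp\cap{\rm im}\,Q$ is
finite-dimensional, and correspondingly $z=z'+z''$. When $\|Q(y)-Q\|<1$, the
operator $I-Q$ is injective on $\ker Q(y)$. So near $\Omega$ the set $M'$ is
given by $(I-Q)(I-Q(y))(o+z)=0$, that is, by
\begin{equation}\label{graph}
z''=(I-Q)(Q(y)-Q)(o+z).
\end{equation}
The right-hand side and its first two derivatives are at most $C\epsilon$ on
$\Omega$. By the implicit function theorem, near each of its points in $\Omega$
the set $M'$ is the graph of a smooth function $z''$ of $z'$, whose first two
derivatives at that point are at most $C\epsilon$. By equivariance $M'$ is a
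submanifold of dimension $\dim U$.

Let $v$ be tangent to $M'$ at such a point $z$. It is the velocity of a curve
in $M'$ whose Euclidean acceleration $a$ satisfies $\|a\|\le C\epsilon\|v\|^2$.
Geodesics of the Klein model are straight lines, so the covariant acceleration
of the curve differs from $a$ by a multiple of $v$. The hyperbolic length
$|\cdot|$ of any vector $\zeta$ at $z$ satisfies
\[
(1-\|z\|^2)^{-1/2}\|\zeta\|\le|\zeta|\le(1-\|z\|^2)^{-1}\|\zeta\|.
\]
Hence $|{\rm II}(v,v)|\le|a|\le C\epsilon|v|^2$. This bound holds on all of
$M'$ by equivariance.

It remains to find an invariant component. Put $r_0=\tanh(R+1)-\tanh R$. For
each $z'$ with $\|z'\|\le\tanh R$, the right-hand side of (\ref{graph}) is a
contraction of the ball $\|z''\|\le r_0$. Its fixed point depends continuously
on $z'$, so these solutions form a connected subset $M_0$ of $M'$. By
(\ref{graph}), $M_0$ contains every point of $M'$ within distance $R$ of $o$.
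Let $y_0\in M_0$ be the point with $z'=0$. It is within distance $1$ of $o$, so
$sy_0\in M_0$ for all $s\in S$. The component $M$ of $M'$ containing $M_0$ is
therefore $G$-invariant.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ be a hyperbolic group with a hierarchy of finite height. Then
\begin{enumerate}
\item $G$ acts convex cocompactly on $\HH^\infty$.
\item For every $\epsilon>0$, $G$ acts convex cocompactly on a complete, simply
connected, finite-dimensional Riemannian manifold with sectional curvatures in
$[-1-\epsilon,-1]$.
\end{enumerate}
In particular $G$ acts properly and cocompactly on a proper finite-dimensional
CAT($-1$) space.
\end{theorem}

\begin{proof}
We may assume that $G$ is infinite. It is cubulated by Theorem \ref{wise}, so
(1) is Theorem \ref{infinite}.

Let $M$ be given by Theorem \ref{submanifold}, with $\eta<1$ small. It is
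complete in the induced metric, since it is a closed subset. By the Gauss
equation its sectional curvatures lie in $[-1-2\eta^2,-1+\eta^2]$. Let $y(t)$
be a unit speed geodesic of $M$, and put $f(t)=\cosh d(y(0),y(t))$. In the
Lorentz space $y''=y+{\rm II}(y',y')$, so
\[
f''\ge f-\eta\sqrt{f^2-1}\ge(1-\eta)f.
\]
As $f(0)=1$ and $f'(0)=0$, we get $d(y(0),y(t))\ge\sqrt{1-\eta}\;t$. Thus $M$
has no geodesic loops and is simply connected, and its inclusion in
$\HH^\infty$ is bi-Lipschitz. By Theorem \ref{infinite} the orbit maps
$G\to M$ are quasi-isometric embeddings. Rescale the metric of $M$ and apply
Lemma \ref{cc}. This proves (2), and the closed convex hull of an orbit in $M$
is the required CAT($-1$) space.
\end{proof}

\section{Consequences and questions}

\subsection*{\it Malnormality}

Gluing an acylindrical hyperbolic 3-manifold to another hyperbolic 3-manifold
along an incompressible surface gives a hyperbolic manifold in which the
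surface is quasifuchsian \cite{McM}. Mitra \cite[Proposition 5.1]{Mitra} proved
the coarse version of this for groups. We can now restore the geometric
conclusion.

\begin{proposition}\label{malnormal}
Let $G=G_1*_HG_2$, where $G_1$ and $G_2$ are cubulated hyperbolic groups, and
$H$ is quasiconvex in both and malnormal in one of them. Then $G$ has actions
as in Theorem \ref{main}, and their restrictions to $H$ are convex cocompact.
\end{proposition}

\begin{proof}
The group $G$ is hyperbolic by \cite{BF}. The subgroup $H$ is quasiconvex in
$G$ by \cite[Proposition 5.1]{Mitra}, and so has finite height. Hence $G$ has a
hierarchy of finite height. Apply Theorem \ref{main} to $G$, and Lemma \ref{cc}
to $H$.
\end{proof}

\subsection*{\it Cubulated hyperbolic groups}

\begin{corollary}\label{examples}
The conclusions of Theorem \ref{main} hold for finitely presented $C'(1/6)$
groups, one-relator groups with torsion, hyperbolic free-by-cyclic groups, and,
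with overwhelming probability, random groups at density less than $1/6$.
\end{corollary}

\begin{proof}
These groups are hyperbolic, and they are cubulated by \cite{WiseSC},
\cite{Wise}, \cite{HagW} and \cite{OW} respectively.
\end{proof}

The recent preprint \cite{OAI} asserts that all hyperbolic one-relator groups
are virtually compact special. Granting this, they can be added to the list.

Theorem \ref{infinite} also controls lengths. Write $\ell_X(\gamma)$ and
$\ell_\rho(\gamma)$ for stable translation lengths in $X$ and in $\HH^\infty$.

\begin{corollary}
Let a hyperbolic group $G$ act properly and cocompactly on a CAT(0) cube
complex $X$. There are convex cocompact actions $\rho_k$ of $G$ on
$\HH^\infty$ and numbers $\lambda_k>0$ such that
$\ell_{\rho_k}(\gamma)/(\lambda_k\ell_X(\gamma))\to1$, uniformly over the
elements $\gamma$ of infinite order.
\end{corollary}

\begin{proof}
Apply Theorem \ref{infinite} with $\eta\to0$ to the pairs $x,\gamma^jx$, and
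let $j\to\infty$.
\end{proof}

\subsection*{\it Other questions}

Part (1) of Theorem \ref{main} does not hold for all hyperbolic groups. An
action of a group with property (T) on $\HH^\infty$ has bounded orbits
\cite[\S2.6]{BHV}. Cocompact lattices in ${\rm PU}(k,1)$, $k\ge2$, have no
convex cocompact action on $\HH^\infty$ either, by the work of Delzant and Py
\cite{DP}.

In Theorem \ref{main} one must give up either finite dimension or exactly
constant curvature. The dimension in part (2) depends on $\epsilon$ through the
index of the subgroup $G'$ in Lemma \ref{projection}, and our argument does not
decide the following.

\begin{question}
Does every hyperbolic group with a hierarchy of finite height act convex
cocompactly on $\HH^k$ for some finite $k$?
\end{question}

Thurston's theorem also covers fibered manifolds, where the edge group has
infinite height. Corollary \ref{examples} includes the free-by-cyclic case,
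because those groups virtually admit other splittings that do have finite
height. We have no such argument for general splittings of infinite height.

\begin{question}
Let $G$ split as in Theorem \ref{mitra}, with cubulated vertex groups and with
$H$ of infinite height. Is $G$ a CAT($-1$) group? Does it act convex
cocompactly on $\HH^\infty$?
\end{question}

\end{document}
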